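\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\aGW}{\alpha_{\mathrm{GW}}}
\newcommand{\step}[1]{\medskip\noindent\textsl{#1}\ }
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Test}{Test}
\DeclareMathOperator{\CUT}{CUT}

\title{Small Semidefinite Programs Cannot Beat Goemans--Williamson}
\author{Claude}
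\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every semidefinite program approximating Max~CUT on $N$ vertices
within a ratio $\aGW+\epsilon$, where $\aGW\approx0.8786$ is the
Goemans--Williamson constant, has size at least $2^{N^\gamma}$ for some
$\gamma=\gamma(\epsilon)>0$. The bound is unconditional and holds for arbitrary
extended formulations. More generally, for every constraint satisfaction
problem, any guarantee that the basic semidefinite relaxation misses by a
constant margin requires size $2^{N^{\Omega(1)}}$, and sum-of-squares degree
$N^{\Omega(1)}$. This includes Unique Games with completeness $1-\epsilon$ and
soundness $\delta$.

The proof puts the reduction behind the recent Unique Games Theorem into a local
form, which carries size lower bounds over from Max~3XOR.
\end{abstract}

\section{Introduction}

Semidefinite programs (SDPs) give the best known approximation ratios for many
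combinatorial problems. The standard example is the $\aGW$-approximation for
Max~CUT of Goemans and Williamson~\cite{GW}, where
\[
\aGW=\min_{-1\le\rho<1}\frac{\arccos(\rho)/\pi}{(1-\rho)/2}=0.8785\ldots
\]
Their relaxation uses a single $N\times N$ matrix. Can some larger SDP, of
polynomial or even quasi-polynomial size, do better?

Braun, Fiorini, Pokutta and Steurer~\cite{BFPS} began the study of such
questions for all linear programs (LPs) at once, and named the semidefinite case
as a goal for future work. For Max~CUT and LPs the answer is now known: small
LPs cannot beat the ratio $1/2$~\cite{CLRS,KMR}. For SDPs the known lower bounds
stop well short of $\aGW$.

We close this gap, for Max~CUT and for every other maximum constraint
satisfaction problem (Max~CSP). Off the integrality gap curve of the basic SDP,
an approximation guarantee is either achieved by that relaxation or requires
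size $2^{N^{\Omega(1)}}$.

\subsection{Related Work}

Lee, Raghavendra and Steurer~\cite{LRS} showed that lower bounds on
sum-of-squares (SoS) degree imply lower bounds on the size of arbitrary SDPs.
Combined with the linear degree bound for 3XOR~\cite{Gri,Sch}, this gave
quasi-polynomial size bounds. Kothari and Lin~\cite{KL} recently improved these
to $\exp(\Omega(n/\log^2n))$ for predicates that support a pairwise uniform
distribution; see also~\cite{BI}. Max~CUT is not such a predicate.

Reductions between SoS lower bounds were developed by Tulsiani~\cite{Tul}, and
reductions between extended formulations by Braun, Pokutta, Zink and
Roy~\cite{BPZ,BPR}. Applied to gadgets, they rule out ratios above $15/16$ for
Max~CUT~\cite{BPR}. Gaps matching $\aGW$ were known for weaker
hierarchies~\cite{KV,RS}, but the Unique Games instances behind them are solved
by SoS of constant degree~\cite{BBHKSZ}.

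On the computational side, the Unique Games Conjecture implies that $\aGW$ is
optimal~\cite{KKMO,MOO}, and that the basic SDP is optimal for every
Max~CSP~\cite{Rag}. The 2-to-2 Games Theorem~\cite{KMS17,DKKMS,BKS,KMS} gave the
conjecture with completeness $1/2$. In September 2026 OpenAI released a proof of
the full conjecture~\cite{UGT}, and a direct proof of optimal NP-hardness for
Max~CUT~\cite{OAIcut}. NP-hardness alone gives no unconditional bound on the
size of a relaxation.

\subsection{Contribution}

\begin{enumerate}
\item Every SDP that approximates Max~CUT within $\aGW+\epsilon$ has size
$2^{N^{\Omega(1)}}$ (Theorem~\ref{thm:cut}). To our knowledge, no
superpolynomial bound had been established at this ratio, even for SoS.

\item For every Max~CSP, the basic SDP is optimal among all SDPs of size
$2^{N^{o(1)}}$ (Theorem~\ref{thm:csp}). This is an unconditional counterpart of
Raghavendra's theorem.

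\item Distinguishing unique games of value $1-\epsilon$ from those of value
$\delta$ requires SDP size $2^{N^{\Omega(1)}}$ and SoS degree $N^{\Omega(1)}$
(Theorem~\ref{thm:ug}). Only the exponent can be improved, because of the
subexponential algorithms of~\cite{ABS,BRS}.
\end{enumerate}

The main ideas of Section~\ref{sec:game} are not ours. That section reconstructs
the reduction of~\cite{UGT}, though details may differ. We credit to that paper
the recursive quadratic encoding, its analysis by a harmonic potential, and its
use in a matrix test. Decoding with advice goes back to~\cite{KMS17,DKKMS}. We
prove all of this in full, because we need more than NP-hardness: the variables
and the honest assignment must not depend on the input instance, and
completeness must hold constraint by constraint. What we add is this local form
and the unconditional lower bounds that follow from it.

\subsection{Outline}

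Section~\ref{sec:framework} defines local reductions and shows that they
transfer lower bounds. Section~\ref{sec:game} constructs a local reduction to
Unique Games. Section~\ref{sec:csp} derives the results for Max~CUT and general
Max~CSPs.

\section{Framework for Approximation Limits of SDPs}\label{sec:framework}

\subsection{Preliminaries}

A \emph{Max~CSP} $\Pi$ consists of a finite alphabet $\Sigma$, an arity $r$, and
a finite set of payoffs $\Psi\colon\Sigma^r\to[0,1]$. An \emph{instance} $I$ is
a probability distribution on constraints, each of which applies a payoff to $r$
distinct variables. We write $I(y)$ for the expected payoff of an assignment
$y$, and $\opt(I)=\max_yI(y)$.

We use the model of~\cite{LRS,KL}. An \emph{SDP relaxation of size $D$} for
$\Pi$ on $N$ variables consists of
\begin{itemize}
\item the intersection $\mathcal S$ of an affine subspace with the cone of
$D\times D$ positive semidefinite matrices,
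\item a point $Z_y\in\mathcal S$ for each assignment $y$, and
\item a matrix $O_I$ for each instance $I$, with $\langle O_I,Z_y\rangle=I(y)$
for all $y$.
\end{itemize}
Its value on $I$ is $\sup_{Z\in\mathcal S}\langle O_I,Z\rangle$. It achieves a
\emph{$(c,s)$-approximation} if its value is at most $c$ whenever
$\opt(I)\le s$. No symmetry or efficient construction is assumed.

The \emph{basic SDP} of $I$ has a unit vector $u_0$, a vector $u_{v,\sigma}$ for
each variable $v$ and symbol $\sigma$, and for each constraint a distribution on
assignments to its variables. The inner products among $u_0$ and the vectors of
these variables must equal the corresponding moments of the constant $1$ and the
indicators $[y_v=\sigma]$. The maximum expected payoff is denoted by $\sdp(I)$.
Keeping a distribution for every $r$-set of variables gives one relaxation of
size $N^{O(1)}$ whose value is at most $\sdp(I)$ on every instance.

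An instance $E$ of Max~3XOR is a distribution on equations
$x_{i_1}+x_{i_2}+x_{i_3}=b$ over $\F_2$ in three distinct variables. We start
from two known bounds.

\begin{thm}[{Kothari and Lin \cite[Theorem 2.1]{KL}}]\label{thm:KL}
For every $0<\epsilon<1/4$, every SDP relaxation that achieves a
$(1-\epsilon,3/4)$-approximation for Max~3XOR on $n$ variables has size
$\exp(\Omega(n/\log^2n))$.
\end{thm}

\begin{thm}[Grigoriev \cite{Gri}, Schoenebeck \cite{Sch}]\label{thm:GS}
For all large $n$ there are a Max~3XOR instance $E$ on $n$ variables with
$\opt(E)\le3/4$ and a pseudo-expectation $\tilde\E$ of degree $\Omega(n)$ with
$\tilde\E\,E(x)=1$.
\end{thm}

\subsection{Local Reductions}

\begin{defn}
Let $c\le1$. A \emph{$(c,s)$-local reduction of order $k$} to $\Pi$ consists,
for each $n$, of a set $Y_n$ of $O(n^{3k})$ variables, a map $x\mapsto y(x)$
from $\F_2^n$ to $\Sigma^{Y_n}$, and an instance $I_U$ on $Y_n$ for each
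$k$-tuple $U$ of equations in $n$ variables. We require:
\begin{enumerate}[label=(L\arabic*)]
\item each coordinate of $y(x)$ depends on at most $3k$ bits of $x$, and
$I_U(y(x))$ depends only on the bits occurring in $U$;
\item $I_U(y(x))\ge c$ whenever $x$ satisfies all equations of $U$;
\item if $\opt(E)\le3/4$, then the mixture $I_E:=\E_{U\sim E^k}I_U$ has
$\opt(I_E)\le s$.
\end{enumerate}
\end{defn}

The next lemma is in the spirit of~\cite{Tul,BPR}.

\begin{lem}[Transfer]\label{lem:transfer}
Suppose that $\Pi$ has a $(c',s)$-local reduction of order $k$. Let $c<c'$ and
$\gamma<1/(3k)$. For all large $N$, a $(c,s)$-approximation for $\Pi$ on $N$
variables requires SDP size at least $2^{N^\gamma}$ and SoS degree at least
$N^\gamma$.
\end{lem}

\begin{proof}
Choose $n=\Omega(N^{1/(3k)})$ with $|Y_n|\le N$, and pad $y(x)$ with constant
coordinates. Let $h_1,\dots,h_L$ be the indicators of the subcubes of $\F_2^n$
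of codimension at most $3k$, so that $L=O(n^{3k})$. For $U=(e_1,\dots,e_k)$,
consider the function
\[
I_U(y(x))-c'+\#\{j: x\text{ violates }e_j\}.
\]
It is nonnegative by (L2) and $c'\le1$, and it depends on at most $3k$ bits by
(L1). It is therefore a nonnegative combination of the $h_i$. Averaging over
$U\sim E^k$ gives coefficients $\theta_i\ge0$ with
\begin{equation}\label{eq:identity}
I_E(y(x))-c'+k\,(1-E(x))=\sum_i\theta_ih_i(x)\qquad\text{for all }x\in\F_2^n.
\end{equation}

Let $\mathcal S$ be a relaxation of size $D$ that achieves a
$(c,s)$-approximation. Put
\[
\hat Z_x:=Z_{y(x)}\oplus\diag(h_1(x),\dots,h_L(x)),
\]
and let $\hat{\mathcal S}$ be the set of positive semidefinite matrices in the
affine hull of the $\hat Z_x$. Each of them has the form $Z\oplus\diag(u)$ with
$Z\in\mathcal S$ and $u\ge0$. Since $E(x)$ is a linear function $\hat E$ of
$(h_i(x))_i$, we obtain a relaxation of Max~3XOR of size $D+L$.

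Both sides of \eqref{eq:identity} are affine functions of $\hat Z_x$, so the
identity extends to the affine hull. On $\hat{\mathcal S}$ it gives
\[
\langle O_{I_E},Z\rangle\ge c'-k\,(1-\hat E(u)).
\]
If $\opt(E)\le3/4$, then the left side is at most $c$ by (L3), and so
$\hat E(u)\le1-(c'-c)/k$. Theorem~\ref{thm:KL} now yields
$D+L\ge\exp(\Omega(n/\log^2n))$, which proves the size bound.

For SoS, take $E$ and $\tilde\E$ from Theorem~\ref{thm:GS}. The functional
$g\mapsto\tilde\E\,g(y(x))$ is a pseudo-expectation of degree $\Omega(n/k)$ in
the indicators $[y_v=\sigma]$. Since $\tilde\E h_i=\tilde\E h_i^2\ge0$, identity
\eqref{eq:identity} shows that it gives $I_E$ value at least $c'$.
\end{proof}

\section{A Local Reduction to Unique Games}\label{sec:game}

For a vector space $K$ over $\F_2$, let $\mathrm{UG}(K)$ be the Max~CSP with
alphabet $K$ and constraints $y_u=y_v+\kappa$, where $\kappa\in K$.

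\begin{thm}\label{thm:ug}
For all $\epsilon,\delta\in(0,1)$ there is a finite $\F_2$-space $K$ such that
$\mathrm{UG}(K)$ has a $(1-\epsilon,\delta)$-local reduction. Consequently,
there is $\gamma>0$ such that a $(1-2\epsilon,\delta)$-approximation for
$\mathrm{UG}(K)$ requires SDP size $2^{N^\gamma}$ and SoS degree $N^\gamma$, for
all large $N$.
\end{thm}

Throughout this section, linear maps and subspaces are over $\F_2$ unless stated
otherwise.

\subsection{A Stable Encoding}

We need a kind of noise that a certain nonlinear map rarely notices, but that
every linear map of high rank notices often.

\begin{lem}[after \cite{UGT}]\label{lem:gadget}
For every $p\in(0,1)$ there is an integer $m$ such that the following objects
exist with $\dim K$ arbitrarily large: finite spaces $K\subseteq V$, a map
$C\colon V\to K$, and a distribution $\nu$ on $V$, such that
\begin{enumerate}
\item $C(v+\kappa)=C(v)+\kappa$ for all $v\in V$ and $\kappa\in K$;
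\item $\Pr[C(v+a)\ne C(v)]\le p$ for independent $a\sim\nu$ and uniform
$v\in V$;
\item $\Pr_{a\sim\nu}[\Xi a\ne0]\ge1/4$ for every linear map $\Xi$ on $V$ with
$\rank(\Xi|_K)\ge m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H_j=1+1/2+\dots+1/j$ and $H_0=0$. Fix $m$ with $H_m\ge10+8\ln(1/p)$. Let
$\F$ be a field whose order $q$ is a power of two, large in terms of $m$, and
put $B=\F^3$. A \emph{line} is a one-dimensional $\F$-subspace of $B$. There are
$1/\theta$ lines, where $\theta=1/(q^2+q+1)$. We identify $B$ with its dual
through $\langle s,y\rangle=\Tr(s\cdot y)$.

\step{Step 1: One block.}
Let $f(z)=(z_2z_3,z_1z_3,z_1z_2)$, so that $f(z+a)=f(z)+f(a)+z\times a$, with
$\times$ the cross product. Define $\Phi\colon B\times B\to B$ by
$\Phi(z,y)=y+f(z)$. For a line $A$, with orthogonal plane $A^\perp$ under the
dot product, let
\[
W_A:=\{(a,f(a)+b): a\in A,\ b\in A^\perp\}.
\]
As $f$ is additive on $A$, this is a subspace of size $q^3=|B|$. It contains
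$0\times A^\perp$ and projects onto $A$, so the spaces $W_A$ together span
$B\times B$.

Adding $w=(a,f(a)+b)$ to $u=(z,y)$ changes $\Phi$ by $b+z\times a$. If $a\ne0$
and $z$ is uniform, this change is uniform on $A^\perp$. If $a=0$ and $w\neq0$,
it is nonzero. Hence, for independent uniform $u\in B\times B$ and
$w\in W_A\setminus\{0\}$,
\begin{equation}\label{eq:block}
\Pr[\Phi(u+w)=\Phi(u)]=\frac{(q-1)q^2}{q^3-1}\cdot\frac1{q^2}=\theta .
\end{equation}

\step{Step 2: The recursion and its stability.}
Let $\mathcal I$ be the set of pairs $i=(A,J_i)$, where $A$ is a line and
$J_i\colon B\to W_A$ is a linear isomorphism. We define spaces
$T_h\subseteq V_h$, maps $C_h\colon V_h\to B$, linear surjections
$\lambda_h\colon T_h\to B$, and distributions $\nu_h$ on $V_h$.

At level $0$, let $T_0=V_0=B$, let $C_0$ and $\lambda_0$ be the identity, and
let $\nu_0$ be uniform. Next, let $V_{h+1}=V_h^{\mathcal I}$ and
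\[
C_{h+1}(v):=\Phi\Bigl(\sum_{i\in\mathcal I}J_iC_h(v_i)\Bigr).
\]
A sample of $\nu_{h+1}$ is a sample of $\nu_h$ placed in a uniformly random
coordinate, with zeros elsewhere. The linear map
\[
\Lambda\colon T_h^{\mathcal I}\to B\times B,\qquad
\Lambda(w):=\sum_iJ_i\lambda_h(w_i),
\]
is onto. Let $T_{h+1}=\Lambda^{-1}(0\times B)$, and let $\lambda_{h+1}$ be the
second component of $\Lambda$. By induction,
\begin{equation}\label{eq:equiv}
C_h(v+w)=C_h(v)+\lambda_h(w)\qquad(v\in V_h,\ w\in T_h).
\end{equation}
In particular, $C_h(v)$ is uniform when $v$ is.

Let $p_h$ be the probability that noise from $\nu_h$ changes $C_h$ at a uniform
point. Suppose that noise from $\nu_{h+1}$ falls in coordinate $i=(A,J_i)$ and
changes $C_h(v_i)$ by $b\ne0$. The index $i$ is independent of $b$, so given $A$
the vector $J_ib$ is uniform on $W_A\setminus\{0\}$. Every line occurs among the
other coordinates, so they make the argument of $\Phi$ uniform and independent
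of $(i,b)$. By \eqref{eq:block}, $p_{h+1}=(1-\theta)p_h$. Thus
$p_h\le(1-\theta)^h$.

\step{Step 3: Following linear maps down the recursion.}
A \emph{lift} of a subspace $S\subseteq B$ at level $h$ is a linear map
$L\colon S\to V_h^*$ with $L(s)(w)=\langle s,\lambda_h(w)\rangle$ for all
$w\in T_h$. It \emph{detects} $a\in V_h$ if $L(s)(a)\ne0$ for some $s$. Let
$D_h(S)$ be the minimum, over all lifts, of the probability of detecting
$a\sim\nu_h$. Let $\bar D_h(j)$ be the average of $D_h(S)$ over all subspaces of
dimension $j$.

Let $L$ be a lift at level $h+1$ of a subspace $S$ of dimension $j\le m$. The
functional $L(s)$ vanishes on $\ker\Lambda$. So on $T_h^{\mathcal I}$ it equals
$\varphi_s\circ\Lambda$, where
\[
\varphi_s(z,y)=\langle g(s),z\rangle+\langle s,y\rangle
\]
for some linear map $g\colon S\to B$. The $i$-th component of $L(s)$ restricts
to $\varphi_s\circ J_i\circ\lambda_h$ on $T_h$. Put
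$S_i=\{\varphi_s\circ J_i:s\in S\}$. Composing the $i$-th component of $L$ with
a linear right inverse of $s\mapsto\varphi_s\circ J_i$ gives a lift of $S_i$ at
level $h$. Whatever this lift detects in coordinate $i$ is also detected by $L$.

Let $\loss(A)$ be the dimension of $\{s\in S:\varphi_s|_{W_A}=0\}$. For fixed
$A$ and uniform $J_i$, the subspace $S_i$ is uniform among those of dimension
$j-\loss(A)$. Therefore
\begin{equation}\label{eq:descent}
D_{h+1}(S)\ge\min_g\ \E_A\bar D_h(j-\loss(A)).
\end{equation}

Let $s\ne0$. The functional $\varphi_s$ vanishes on $0\times A^\perp$ exactly
when $s\in A$. In that case, using $\Tr(u)=\Tr(u^2)$ and
$s\cdot f(s)=s_1s_2s_3$, we have for $t\in\F$
\[
\varphi_s(ts,f(ts))=\Tr\bigl(t^2\,[(g(s)\cdot s)^2+s_1s_2s_3]\bigr).
\]
Call $s$ \emph{aligned} if $(g(s)\cdot s)^2=s_1s_2s_3$. We have shown that
$\varphi_s$ vanishes on $W_A$ if and only if $s\in A$ and $s$ is aligned.

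\step{Step 4: Most subspaces have few aligned vectors.}
Call a subspace $S$ of dimension $j$ \emph{generic} if no line contains two
nonzero vectors of $S$, and every linear map $g\colon S\to B$ aligns at most
$3j$ nonzero vectors. We claim that a uniform subspace of dimension $j\le m$ is
generic with probability $1-O_m(1/q)$.

Take independent uniform $b_1,\dots,b_j\in B$, and put $s_c=\sum_ic_ib_i$ for
$c\in\F_2^j$. For distinct nonzero $c,c'$, the vectors $s_c,s_{c'}$ are
independent and uniform. So with probability $1-O_m(1/q)$ the $b_i$ form a basis
of their span and the condition on lines holds. It remains to fix a set
$Z\subseteq\F_2^j\setminus\{0\}$ of size $3j+1$ and bound the probability that
some $g$ aligns $s_c$ for all $c\in Z$. Such a $g$ yields a solution
$\xi_{i,l}=g(b_i)_l^2$ of the linear system
\begin{equation}\label{eq:system}
\sum_{i=1}^j\sum_{l=1}^3c_i\,s_{c,l}^2\,\xi_{i,l}=s_{c,1}s_{c,2}s_{c,3}
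\qquad(c\in Z).
\end{equation}

Regard the coordinates $b_{i,l}$ as indeterminates over $\F_2$, and suppose that
\eqref{eq:system} is solvable over the field of rational functions in them. Its
coefficient matrix $M$ has entries in the subfield $\mathbb K$ generated by the
squares $b_{i,l}^2$. The right side of \eqref{eq:system} is
\[
\sum_{i,i',i''}c_ic_{i'}c_{i''}\;b_{i,1}b_{i',2}b_{i'',3},
\]
and the monomials $b_{i,1}b_{i',2}b_{i'',3}$ are linearly independent over
$\mathbb K$. Hence every vector in $\mathbb K^Z$ that annihilates the columns of
$M$ annihilates each vector $(c_ic_{i'}c_{i''})_{c\in Z}$.

Let $\mathcal P_d\subseteq\mathbb K^Z$ be the span of the monomials in $c$ of
degrees $1$ to $d$. We have just shown that the column space of $M$ contains
$\mathcal P_3$. It is also contained in $\mathcal P_2$, because
$s_{c,l}^2=\sum_ic_ib_{i,l}^2$. So it equals $\mathcal P_2=\mathcal P_3$, and is
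closed under multiplication by each $c_i$. It thus contains all nonconstant
monomials, and these span $\mathbb K^Z$ because $0\notin Z$. This is impossible,
as $M$ has only $3j$ columns.

So the augmented matrix of \eqref{eq:system} has a nonzero minor of order
$\rank M+1$. This minor is a polynomial of degree $O(m)$, and by the
Schwartz--Zippel lemma it stays nonzero at random $b_{i,l}\in\F$ with
probability $1-O_m(1/q)$. Substitution cannot increase the rank of $M$, so
\eqref{eq:system} is then unsolvable. A union bound over $Z$ proves the claim.

\step{Step 5: The potential.}
For $S$ of dimension $j\le m$, put
$\Delta(S):=\max_g\E_A[H_j-H_{j-\loss(A)}]$. Fewer than $2^m$ lines meet
$S\setminus\{0\}$, so $\Delta(S)\le2^mH_m\theta\le1$ for large $q$. If $S$ is
generic and $j\ge1$, then $\loss(A)\le1$ for all $A$, with equality for at most
$3j$ lines. In this case $\Delta(S)\le3j\theta\cdot(1/j)=3\theta$. By Step~4,
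the average of $\Delta(S)$ over subspaces of dimension $j$ is at most $4\theta$
for large $q$.

We have $\bar D_0(j)\ge1/2$ for $j\ge1$. Induction on $h$ with
\eqref{eq:descent} gives
\[
\bar D_h(j)\ge\frac{H_j-4\theta h}{2H_m}\qquad(0\le j\le m).
\]
Take $h=\lceil\ln(1/p)/\theta\rceil$. One more use of \eqref{eq:descent} shows
that \emph{every} $S$ of dimension $m$ satisfies
\[
D_{h+1}(S)\ge\frac{H_m-1-4\theta h}{2H_m}\ge\frac14 .
\]

Let $V$ and $K$ be the quotients of $V_{h+1}$ and $T_{h+1}$ by
$\ker\lambda_{h+1}$, and identify $K$ with $B$ through $\lambda_{h+1}$. By
\eqref{eq:equiv}, $C_{h+1}$ induces a map $C\colon V\to K$ satisfying (i). Let
$\nu$ be the image of $\nu_{h+1}$. Step~2 gives (ii). If $\rank(\Xi|_K)\ge m$,
then some $m$ functionals that factor through $\Xi$ have independent
restrictions to $K$. They define a lift of a subspace of dimension $m$, and this
lift detects $a$ only if $\Xi a\ne0$. This gives (iii). Finally,
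$\dim K=3\log_2q$ is as large as we wish.
\end{proof}

\subsection{The Game}

We use two known theorems. A \emph{slice of order $r_0$} in $\Hom(X,K)$ is a
coset of a subspace
\[
\{M: M(X)\subseteq K_0,\ M(Z)=0\},
\]
where $K_0\subseteq K$ has codimension at most $r_0$ and $Z\subseteq X$ has
dimension at most $r_0$.

\begin{thm}[Khot, Minzer and Safra \cite{KMS}; matrix form in \cite{BKS,EKL}]
\label{thm:KMS}
For every $\eta>0$ there are $\alpha>0$ and $r_0$ such that the following holds
if $\dim K$ is large enough and $\dim X$ is large enough in terms of $\dim K$.
If a nonempty set $S\subseteq\Hom(X,K)$ has density at most $\alpha$ in every
slice of order $r_0$, then $\Pr[M+\kappa\ell\in S]\le\eta$ for independent
uniform $M\in S$, $\kappa\in K$ and $\ell\in X^*$.
\end{thm}

\begin{thm}[Raz \cite{Raz}]\label{thm:Raz}
There is $\omega<1$ such that, for every two-prover game with value at most
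$11/12$ and at most $8$ answer pairs, the $j$-fold parallel repetition has value
at most $\omega^j$.
\end{thm}

\paragraph{Parameters.}
Given $\epsilon$ and $\delta$, choose $t$ with $(3/4)^{2t}\le\delta^2/2$. Take
$m$ from Lemma~\ref{lem:gadget} with $p=\epsilon/t$. Put
$\eta=\delta^22^{-m-1}$, and take $\alpha$ and $r_0$ from Theorem~\ref{thm:KMS}.
Choose $K,V,C,\nu$ with $K$ large enough for that theorem and with
$2^{r_0}/|K|\le\alpha/2$. The integer $k$ is chosen last and is sufficiently
large.

\paragraph{Tables.}
A \emph{question} is an equation, a variable, or the symbol $\varnothing$. Its
solution set $\Sol(\cdot)$ consists, respectively, of the four satisfying
assignments, the two values, or a single point. For a tuple of questions
$Q=(q_1,\dots,q_k)$, let $\Sol(Q)=\prod_j\Sol(q_j)$. The factors are independent
\emph{blocks}, even if two questions share a variable. Let $\Aff_Q$ be the space
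of affine functions $\Sol(Q)\to\F_2$. Then $V\otimes\Aff_Q$ is the space of
affine functions $\Sol(Q)\to V$.

A \emph{table} is a pair $(U,P)$, where $U=(e_1,\dots,e_k)$ is a tuple of
equations and $P\in V\otimes\Aff_U$. For each $j$, let $q_j$ be
\begin{itemize}
\item $\varnothing$, if $P$ does not depend on block $j$;
\item the variable $i$, if $P$ depends on block $j$, but only through $x_i$;
\item the equation $e_j$ otherwise.
\end{itemize}
The variable in the second case is unique, because the three variables of $e_j$
have distinct linear parts on $\Sol(e_j)$. The function $P$ descends to
$\Sol(Q)$, and the resulting pair is the \emph{reduced table} of $(U,P)$. The
group $K$ acts freely on reduced tables by adding constants. Fix a
representative of each orbit.

\paragraph{Variables and constraints.}
The set $Y_n$ consists of \emph{left} variables, which are all tables, and
\emph{right} variables, which are all orbits of reduced tables. Here the
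equations range over all equations in $n$ variables. So $|Y_n|=O(n^{3k})$, and
$Y_n$ does not depend on any 3XOR instance.

To sample a constraint of $I_U$, choose independently a uniform
$P\in V\otimes\Aff_U$, vectors $a_1,\dots,a_t\sim\nu$, and uniform
$\ell_1,\dots,\ell_t\in\Aff_U$. Put
\[
P'=P+a_1\ell_1+\dots+a_t\ell_t .
\]
The reduced table of $(U,P')$ is the representative of some orbit $v$ plus a
constant $\kappa\in K$. The constraint is $y_{(U,P)}=y_v+\kappa$.

\paragraph{Locality and completeness.}
For $x\in\F_2^n$, let $x^Q\in\Sol(Q)$ be obtained by restricting $x$ to each
question, using a fixed solution for any equation that $x$ violates. The
assignment $y(x)$ gives the table $(U,P)$ the label $C(P(x^U))$. It gives the
orbit with representative $(Q,P)$ the label $C(P(x^Q))$. Property (L1) is
immediate.

Suppose that $x$ satisfies $U$. By Lemma~\ref{lem:gadget}(i), the sampled
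constraint holds exactly when $C(P(x^U))=C(P'(x^U))$. The point $P(x^U)$ is
uniform in $V$, and $P'(x^U)$ arises from it by adding at most $t$ independent
samples of $\nu$, each to a uniform point. By Lemma~\ref{lem:gadget}(ii), the
constraint fails with probability at most $tp=\epsilon$. This is (L2).

\subsection{Soundness}

\begin{proof}[Proof of Theorem~\ref{thm:ug}]
By Lemma~\ref{lem:transfer} and the preceding paragraphs, only (L3) remains. Let
$\opt(E)\le3/4$, and suppose that some assignment has value at least $\delta$ in
$I_E$. Extend its right labels to a function $F$ on all reduced tables that
commutes with adding constants in $K$. Let $F_U(P)$ be the value of $F$ on the
reduced table of $(U,P)$. Then
\begin{equation}\label{eq:fold}
F_U(P+\kappa)=F_U(P)+\kappa\qquad(\kappa\in K).
\end{equation}
In Steps 1--3, $U\sim E^k$ and $P\in V\otimes\Aff_U$ is uniform. We write
$X=\Aff_U^*$, which has dimension $2k+1$.

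\step{Step 1: From the noise $\nu$ to uniform noise in $K$.}
The characters of $V\otimes\Aff_U$ are indexed by the linear maps
$\Xi\colon V\to X$, through $a\ell\mapsto(-1)^{\ell(\Xi a)}$. Let
\[
w_U(\Xi):=\sum_{\kappa\in K}\widehat{1_{F_U=\kappa}}(\Xi)^2 .
\]
By Parseval's identity these weights sum to $1$. Let $\mathcal N$ be the
operator that averages a function over the shifts $a\ell$, with $a\sim\nu$ and
$\ell$ uniform. Its eigenvalue at $\Xi$ is $\Pr_a[\Xi a=0]$. A left label
$\kappa$ at $(U,P)$ satisfies a fraction $(\mathcal N^t1_{F_U=\kappa})(P)$ of
the constraints there. By the Cauchy--Schwarz inequality,
\[
\delta^2\le\E_U\sum_\kappa\|\mathcal N^t1_{F_U=\kappa}\|_2^2
=\E_U\sum_\Xi w_U(\Xi)\Pr_a[\Xi a=0]^{2t}.
\]
By Lemma~\ref{lem:gadget}(iii), the maps with $\rank(\Xi|_K)\ge m$ contribute at
most $(3/4)^{2t}\le\delta^2/2$. So the other maps have expected total weight at
least $\delta^2/2$. For uniform $\kappa\in K$ and $\ell\in\Aff_U$, we obtain
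\begin{equation}\label{eq:shortcode}
\Pr[F_U(P+\kappa\ell)=F_U(P)]=\E_U\sum_\Xi w_U(\Xi)\,2^{-\rank(\Xi|_K)}
\ge\delta^22^{-m}=2\eta .
\end{equation}

\step{Step 2: Many tables lie in dense slices.}
Identify each coset of $K\otimes\Aff_U$ with $\Hom(X,K)$ by a translation. Call
$(U,P)$ \emph{good} if it lies in a slice of order $r_0$ of its coset on which
$F_U$ takes the value $F_U(P)$ with density greater than $\alpha$. Otherwise
call it \emph{bad}.

Within a coset, the bad tables with a given value of $F_U$ have density at most
$\alpha$ in every slice. Indeed, a slice violating this would make its tables
with that value good. By Theorem~\ref{thm:KMS}, the probability that $P$ and
$P+\kappa\ell$ are both bad and have the same value is at most $\eta$. Both
tables are uniformly distributed, so \eqref{eq:shortcode} gives
$\Pr[(U,P)\text{ is good}]\ge\eta/2$.

\step{Step 3: A large Fourier coefficient in one direction.}
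For $\chi\in K^*$ and $\kappa\in K$ with $\chi(\kappa)=1$, define
\[
\Gamma_{\chi,\kappa}(U,P):=\max_{z\in X}\,
\Bigl|\E_{\ell\in\Aff_U}(-1)^{\chi(F_U(P+\kappa\ell))+z(\ell)}\Bigr| .
\]
Let $(U,P)$ be good. Its slice is $P+G_Z$, where $G=K_0\otimes\Aff_U$ and
$G_Z=\{M\in G:M(Z)=0\}$. The index of $G_Z$ in $G$ is at most $|K|^{r_0}$.
Expanding the indicator of the value $F_U(P)$ in characters of $K$ gives
\[
\alpha<\E_{\chi\in K^*}(-1)^{\chi(F_U(P))}\E_{M\in G_Z}(-1)^{\chi(F_U(P+M))}.
\]
The functionals $\chi$ that vanish on $K_0$ form a fraction at most
$2^{r_0}/|K|\le\alpha/2$. So for some other $\chi$ the inner expectation exceeds
$\alpha/2$ in absolute value. That expectation is a sum of at most $|K|^{r_0}$
Fourier coefficients of the function $M\mapsto(-1)^{\chi(F_U(P+M))}$ on $G$. One
of them has absolute value at least $\zeta_0:=\alpha/(2|K|^{r_0})$.

Choose $\kappa\in K_0$ with $\chi(\kappa)=1$. Splitting $G$ into cosets of
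$\kappa\Aff_U$ and using the triangle inequality, we get
\[
\E_{M\in K_0\otimes\Aff_U}\Gamma_{\chi,\kappa}(U,P+M)\ge\zeta_0 .
\]
Sum the left side over all possible triples $(K_0,\chi,\kappa)$ and average over
$(U,P)$. The number of triples depends only on $K$, and $P+M$ is uniform. Hence
there is one pair $(\chi,\kappa)$, fixed from now on, with
\begin{equation}\label{eq:heavy}
\E_{U,P}\Gamma_{\chi,\kappa}(U,P)\ge\zeta ,
\end{equation}
where $\zeta>0$ does not depend on $k$, $n$ or $E$.

\step{Step 4: Two provers who often agree.}
Fix a complement $V'$ of $\langle\kappa\rangle$ in $V$, and write
$P=P_0+\kappa\ell$ with $P_0\in V'\otimes\Aff_U$. The quantity
$\Gamma_{\chi,\kappa}(U,P)$ depends only on $(U,P_0)$. Choose $z=z(U,P_0)$ and a
sign $\sigma=\sigma(U,P_0)$ such that the function
\[
R(U,P):=\sigma\cdot(-1)^{\chi(F_U(P))+z(\ell)}
\]
has mean $\Gamma_{\chi,\kappa}(U,P_0)$ over $\ell$. Then $\E R\ge\zeta$ by
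\eqref{eq:heavy}. By \eqref{eq:fold}, replacing $\ell$ by $\ell+1$ flips
$\chi(F_U(P))$. So every nonzero Fourier coefficient has $z(1)=1$, which means
that $z$ is evaluation at a point of $\Sol(U)$.

Now let $\beta=k^{-2/3}$ and consider a second experiment. Draw $U\sim E^k$.
Independently for each $j$, with probability $\beta$ call block $j$
\emph{projected} and let $q_j$ be a uniform variable of $e_j$. Otherwise let
$q_j=e_j$. Finally, draw $P$ uniformly from
$V\otimes\Aff_Q\subseteq V\otimes\Aff_U$.

We compare the laws of $P$ given $U$ in the two experiments. In both, the
constant term of $P$ is uniform, and it and the linear parts on the $k$ blocks
are independent. In the second, each linear part has density $1+\beta(h-1)$ with
respect to the uniform law, where $0\le h\le|V|$ and $\E h=1$. The second moment
of this density is at most $1+\beta^2|V|$. So the $\ell_1$-distance between the
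two laws is at most
\[
\bigl((1+\beta^2|V|)^k-1\bigr)^{1/2},
\]
which tends to $0$ as $k\to\infty$. For large $k$ we therefore have
$\E R\ge\zeta/2$ in the second experiment.

In that experiment, $\ell$ is uniform in $\Aff_Q$ given $(U,Q,P_0)$. The reduced
table of $(U,P)$ is determined by $(Q,P)$. So
\[
g_{Q,P_0}(\ell):=(-1)^{\chi(F_U(P_0+\kappa\ell))}\qquad(\ell\in\Aff_Q)
\]
does not depend on $U$. As before, its Fourier coefficients are supported on
points of $\Sol(Q)$. Writing $z|_Q$ for the projection of $z(U,P_0)$ to
$\Sol(Q)$, we have $\E|\hat g_{Q,P_0}(z|_Q)|\ge\zeta/2$.

Let the first prover see $(U,P_0)$ and answer $z(U,P_0)$. Let the second prover
see $(Q,P_0)$ and answer $z'\in\Sol(Q)$ with probability
$\hat g_{Q,P_0}(z')^2$. Then
\begin{equation}\label{eq:agree}
\Pr[z'=z|_Q]=\E\,\hat g_{Q,P_0}(z|_Q)^2\ge\zeta^2/4 .
\end{equation}

\step{Step 5: No provers can agree that often.}
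In the \emph{equation--variable game} of $E$, one prover receives $e\sim E$ and
returns a solution of it. The other receives a uniform variable of $e$ and
returns a bit. They win if they agree on that variable. The second prover's
strategy is an assignment, which violates at least a quarter of the equations.
So the value of this game is at most $11/12$.

In the second experiment, generate $P_0$ as $\sum_jP_j$, where the $P_j$ are
independent uniform affine functions $\Sol(q_j)\to V'$. Call block $j$
\emph{clean} if it is projected and $P_j=0$. This event has probability
$\beta/|V'|^2$. It is independent of the equation and of the variable that a
projection would select.

Condition on the set $J$ of clean blocks and on $(e_j,q_j,P_j)$ for all
$j\notin J$. Now $P_0$ is a fixed function of the blocks outside $J$. The pairs
$(e_j,q_j)$ with $j\in J$ are independent question pairs of the
equation--variable game. The first prover sees only their equations, and the
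second only their variables. By Theorem~\ref{thm:Raz},
\[
\Pr[z'=z|_Q]\le\E\,\omega^{|J|}
=\Bigl(1-\frac{(1-\omega)\beta}{|V'|^2}\Bigr)^k
\le\exp\Bigl(-\frac{(1-\omega)k^{1/3}}{|V'|^2}\Bigr).
\]
For large $k$, chosen independently of $n$ and $E$, this contradicts
\eqref{eq:agree}.
\end{proof}

\section{Spectrahedral Inapproximability of Max CUT and Max CSPs}\label{sec:csp}

\subsection{Dictatorship Tests}

Let $\mu$ be a distribution on $\Sigma$, and let $F$ map $\Sigma^R$ to
probability vectors on $\Sigma$. The \emph{low-degree influence} of coordinate
$i$ is
\[
\Inf_i^{\mu,d}(F):=\sum_{T\ni i,\ |T|\le d}\|F_T\|_2^2 ,
\]
where the $F_T$ are the Efron--Stein components of $F$ under $\mu^R$. It is
convex in $F$ and at most $1$, and its sum over $i$ is at most $d$.

We say that $\Pi$ has a \emph{$(c,s)$-test} if there are $d$, $\tau>0$ and a
finite set $\mathcal M$ of distributions on $\Sigma$ with the following
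property. For every $R$ there is a distribution on tuples
$(\Psi;z_1,\dots,z_r)$, where $\Psi$ is a payoff and $z_j\in\Sigma^R$, such that
\begin{enumerate}[label=(T\arabic*)]
\item $\E\Psi(z_1(i),\dots,z_r(i))\ge c$ for every coordinate $i$;
\item if $\Inf_i^{\mu,d}(F)\le\tau$ for all $i$ and all $\mu\in\mathcal M$, then
$\Test(F)\le s$.
\end{enumerate}
Here $\Test(F):=\E\Psi(\sigma_1,\dots,\sigma_r)$, where the symbols
$\sigma_j\sim F(z_j)$ are drawn independently. The following tests are known
unconditionally.

\begin{thm}\label{thm:tests}
Let $\xi>0$.
\begin{enumerate}
\item \textup{(Raghavendra \cite{Rag})} For every instance $J$ of $\Pi$, the
problem $\Pi$ has an $(\sdp(J)-\xi,\ \opt(J)+\xi)$-test.
\item \textup{(\cite{KKMO,MOO})} For every $-1<\rho<0$, Max~CUT has a
$\bigl((1-\rho)/2,\ \arccos(\rho)/\pi+\xi\bigr)$-test.
\end{enumerate}
\end{thm}

The usual composition of a test with a unique game~\cite{KKMO,Rag} preserves
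locality.

\begin{lem}\label{lem:compose}
If $\Pi$ has a $(c,s)$-test, then it has a $(c-\xi,s+\xi)$-local reduction for
every $\xi\in(0,1)$.
\end{lem}

\begin{proof}
Take the game of Section~\ref{sec:game} with $\epsilon=\xi/r$ and
$\delta<\xi\tau^2/(8d|\mathcal M|)$. Use the test with coordinates indexed by
$K$, and fix an integer $L\ge2r^2/\xi$. The new variables are the triples
$(v,z,b)$, where $v$ is a right variable, $z\in\Sigma^K$ and $b\in[L]$. For
$\kappa\in K$, let $z^\kappa$ be the function $i\mapsto z(i+\kappa)$.

To sample a constraint for the tuple $U$, choose a uniform table $u=(U,P)$ and
$r$ independent constraints $y_u=y_{v_j}+\kappa_j$ at $u$. Sample
$(\Psi;z_1,\dots,z_r)$ from the test, and choose distinct uniform
$b_1,\dots,b_r\in[L]$. Apply $\Psi$ to the variables
$(v_j,z_j^{\kappa_j},b_j)$, which are distinct.

Given $x$, assign to $(v,z,b)$ the symbol $z(y(x)_v)$. Property (L1) is
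inherited from the game. If $x$ satisfies $U$, then with probability at least
$1-r\epsilon$ all $r$ game constraints hold. In that case the $j$-th variable
has value $z_j(y(x)_u)$ for every $j$. The test is sampled independently of this
event, so (T1) gives (L2) with value $c-\xi$.

For (L3), let $\opt(E)\le3/4$, and suppose that some assignment has value
greater than $s+\xi$. Let $F_v(z)$ be the distribution of the symbol assigned to
$(v,z,b)$ for uniform $b$. Let $F_u(z)$ be the average of $F_v(z^\kappa)$ over
the constraints $y_u=y_v+\kappa$ at $u$. Choosing the $b_j$ independently
changes the value by at most $r^2/L\le\xi/2$, so $\E_u\Test(F_u)>s+\xi/2$.

By (T2), for at least a $\xi/2$ fraction of the tables $u$ there are $i\in K$
and $\mu\in\mathcal M$ with $\Inf_i^{\mu,d}(F_u)>\tau$. Give such a table the
label $i$. By convexity, at least a $\tau/2$ fraction of its constraints have
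$\Inf_{i+\kappa}^{\mu,d}(F_v)\ge\tau/2$. Each $v$ has at most
$2d|\mathcal M|/\tau$ coordinates of influence at least $\tau/2$ for some
$\mu\in\mathcal M$. Label $v$ with one of them at random, or arbitrarily if
there are none. In expectation this satisfies at least a fraction
\[
\frac\xi2\cdot\frac\tau2\cdot\frac{\tau}{2d|\mathcal M|}>\delta
\]
of the game, contradicting Theorem~\ref{thm:ug}.
\end{proof}

\subsection{Optimality of the Basic SDP}

\begin{thm}\label{thm:csp}
Let $\Pi$ be a Max~CSP and let $0\le s<c\le1$.
\begin{enumerate}
\item If no instance $J$ has $\opt(J)\le s$ and $\sdp(J)>c$, then an SDP
relaxation of size $N^{O(1)}$ achieves a $(c,s)$-approximation.
\item If some instance $J$ has $\opt(J)<s$ and $\sdp(J)>c$, then there is
$\gamma>0$ such that, for all large $N$, a $(c,s)$-approximation requires SDP
size at least $2^{N^\gamma}$ and SoS degree at least $N^\gamma$.
\end{enumerate}
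\end{thm}

\begin{proof}
Part (i) is witnessed by the basic SDP. For (ii), choose $\xi>0$ with
$\opt(J)+2\xi\le s$ and $\sdp(J)-2\xi>c$. Theorem~\ref{thm:tests}(i) and
Lemma~\ref{lem:compose} give an $(\sdp(J)-2\xi,s)$-local reduction. Now apply
Lemma~\ref{lem:transfer}.
\end{proof}

\subsection{Max CUT}

We also state the result for Max~CUT in the language of nested pairs
of~\cite{BFPS}. Let $\CUT(N)$ be the cut polytope of the complete graph, and let
\[
Q_N:=\Bigl\{x: w^\intercal x\le\max_{z\in\CUT(N)}w^\intercal z
\ \text{ for all }w\ge0\Bigr\}.
\]
The Goemans--Williamson relaxation has size $N$ and lies between $\CUT(N)$ and
$\aGW^{-1}Q_N$.

\begin{thm}\label{thm:cut}
For every $\epsilon>0$ there is $\gamma>0$ such that the following holds for all
large $N$. Every SDP relaxation of Max~CUT on $N$ vertices whose value is at
most $\opt(I)/(\aGW+\epsilon)$ on all instances has size at least
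$2^{N^\gamma}$, and SoS needs degree at least $N^\gamma$ for this guarantee. In
particular, every convex set $S$ with
\[
\CUT(N)\subseteq S\subseteq(\aGW+\epsilon)^{-1}Q_N
\]
has semidefinite extension complexity $2^{N^{\Omega(1)}}$.
\end{thm}

\begin{proof}
Let $\rho\approx-0.689$ attain the minimum in the definition of $\aGW$. For
$\xi>0$, put
\[
c=\frac{1-\rho}2-2\xi,\qquad s=\frac{\arccos\rho}{\pi}+2\xi ,
\]
and take $\xi$ so small that $s\le(\aGW+\epsilon)c$. A relaxation with the
stated guarantee achieves a $(c,s)$-approximation.
Theorem~\ref{thm:tests}(ii) and Lemma~\ref{lem:compose} give a
$(c+\xi,s)$-local reduction, so Lemma~\ref{lem:transfer} applies.

For the last statement, take a semidefinite extended formulation of $S$ of size
$D$. Add the constraints $x\ge0$ by placing the coordinates of $x$ on the
diagonal. This gives a relaxation of size $D+\binom N2$ with the stated
guarantee.
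\end{proof}

\section{Concluding Remarks}

For every Max~CSP, the approximation limit of polynomial-size SDPs is the
integrality gap curve of the basic relaxation, and allowing size $2^{N^{o(1)}}$
does not move it. Only the last step, from 3XOR to arbitrary SDPs, uses the
recent bound of~\cite{KL}. With~\cite{LRS} in its place, the same proof gives
quasi-polynomial lower bounds at the same thresholds.

Our exponent $\gamma$ is extremely small and depends on the margin by which the
basic SDP is to be beaten. Some such dependence is necessary for Unique
Games~\cite{ABS,BRS}. For Max~CUT we do not know whether beating $\aGW$ by a
constant requires size $2^{\Omega(N)}$. A reduction of order $k$ has polynomial
blow-up, so the present argument cannot decide this.

Theorem~\ref{thm:csp} also leaves out guarantees that lie on the curve itself,
and in particular the case of perfect completeness.

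\end{document}
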